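\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S^2}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\vps}{\varepsilon}
\newcommand{\lv}{\langle v\rangle}
\newcommand{\lu}{\langle u\rangle}
\newcommand{\Tr}{(\partial_t+v_1\partial_x)}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CD}{\mathcal D}
\newcommand{\CE}{\mathcal E}
\newcommand{\CH}{\mathcal H}
\newcommand{\CJ}{\mathcal J}
\newcommand{\CK}{\mathcal K}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CO}{\mathcal O}
\newcommand{\CR}{\mathcal R}
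\newcommand{\CS}{\mathcal S}

\begin{document}

\title[The Boltzmann piston problem with large data]{Large data solutions to a free boundary problem of the Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a slab of hard-sphere gas between a fixed wall and a piston obeying Newton's law, with diffuse reflection on both. Chang, Duan and Liu solved this problem for small perturbations of equilibrium that have a weighted derivative in $L^p$. We remove both restrictions. For any initial position and velocity of the piston, and any nonnegative initial distribution bounded by a multiple of $\lv^{-k}$ with $k>6$, there is a unique global solution. It converges exponentially fast to equilibrium in the weighted supremum norm, with constants that depend on the data only through the mass and the free energy. The proof extends a recent one-dimensional estimate of Zhu to moving walls, turns it into a contraction when the dissipation is small, and obtains uniqueness by duality.
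\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

When a rarefied gas is enclosed by a piston, the gas drives the piston and the piston determines the region filled by the gas. In slab symmetry this leads to a free boundary problem for the Boltzmann equation, which we solve here for data of arbitrary size.

The gas occupies $0<x<L(t)$, and its distribution $F(t,x,v)\ge0$, $v\in\R^3$, satisfies
\begin{equation}\label{BE}
\Tr F=Q(F,F):=Q^+(F,F)-\nu[F]F.
\end{equation}
The molecules are hard spheres. With $B=|(v-u)\cdot\omega|$, $v'=v-[(v-u)\cdot\omega]\omega$ and $u'=u+v-v'$,
\[
Q^+(g,h)(v)=\int_{\R^3}\int_{\Sph}B\,g(v')h(u')\dd\omega\dd u,\qquad \nu[g](v)=2\pi\int_{\R^3}|v-u|g(u)\dd u.
\]
Wall $0$ is fixed, with position and velocity $(L_0,V_0)=(0,0)$. Wall $1$ is the piston, with $(L_1,V_1)=(L,V)$. Let $\gamma_iF(t,v)$ be the trace on wall $i$, and let $c_0=-v_1$, $c_1=v_1-V(t)$ be the outward relative velocities. With $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$, set
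\[
M_i=\sqrt{2\pi}\,\mu(v-V_ie_1),\qquad J_i=\int(c_i)_+\gamma_iF\dd v,\qquad P_i=\int c_i^2\,\gamma_iF\dd v .
\]
Note that $\int(c_i)_\pm M_i\dd v=1$. Reflection is diffuse:
\begin{equation}\label{BC}
\gamma_iF=J_iM_i\quad\text{for }c_i<0,\qquad i=0,1.
\end{equation}
The piston has inverse mass $\CM>0$, is attached to a spring of stiffness $\kappa\ge0$, and faces a reservoir on its right:
\begin{equation}\label{ODE}
\dot L=V,\qquad \dot V=-\kappa(L-1)-\CM\big(P_r(V)-P_1\big),
\end{equation}
where $P_r(V)=\int\{(V-v_1)_+^2+\sqrt{\pi/2}\,(V-v_1)_+\}\mu\dd v$. The function $P_r$ is smooth, with $P_r'>0$ and $P_r(0)=1$. Finally,
\begin{equation}\label{IC}
(F,L,V)|_{t=0}=(F^\ini,L^\ini,V^\ini).
\end{equation}
This is the system of \cite{CDL}, written with $x=1+X_1$, $L=1+x_w$ and $V=v_w$. Three lines of earlier work bear on it.

\begin{itemize}
\item \emph{Moving bodies in a kinetic gas.} Without collisions, recollisions with the body lead to algebraic relaxation \cite{CMP,ACMP}. Duan and Zhang \cite{DZ} treated the Boltzmann equation with a prescribed wall motion. The coupled problem \eqref{BE}--\eqref{IC} was first solved by Chang, Duan and Liu \cite{CDL}. They proved global existence, uniqueness and exponential decay when the mass is $1$, the data are close to $(\mu,1,0)$ in a Gaussian-weighted supremum norm, and $\partial_xF^\ini$ lies in a weighted $L^p$ space with $p>2$.

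\item \emph{Large data in one space dimension.} Interaction estimates go back to Bony \cite{Bo} and Cercignani \cite{Ce}. They gave global strong solutions for truncated collision kernels \cite{BCP,Wy}. Very recently Zhu \cite{Zhu} reached hard spheres. On the line and on the torus he proved global well-posedness, with $\|\lv^kF(t)\|_\infty\le e^{C(1+t)}\|\lv^kF^\ini\|_\infty$ for $k>6$. That result involves no walls, and gives neither a time-uniform bound nor convergence.

\item \emph{Relaxation between fixed diffuse walls.} Exponential decay is known for small perturbations \cite{Guo,Br}, and for large amplitudes that are small in $L^2$ \cite{DW}. For general data, Arkeryd and Nouri \cite{AN} proved convergence in $L^1$ without a rate.
\end{itemize}

Theorem \ref{main} below gives global existence, uniqueness and exponential convergence for \eqref{BE}--\eqref{IC} with no smallness, regularity or compatibility condition. To our knowledge, exponential convergence for arbitrary data of this kind is new even between two fixed walls.

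We take three ideas from \cite{Zhu}: the comparison of gain and loss terms in Lemma \ref{gain}(a),(b); the control of the remainder by the flux across a characteristic; and the use of entropy dissipation to pass from $|v_1-u_1|$ to $|v-u|$. We include proofs of all that we use.

Section \ref{s2} states the theorem and outlines its proof. Section \ref{s3} collects the consequences of the free energy inequality. Section \ref{s4} contains the supremum estimates, and Section \ref{s5} the mechanism of decay. Uniqueness is proved in Section \ref{s6}. Section \ref{s7} constructs the solution and completes the proof. Auxiliary lemmas are in the Appendix.

\section{Main results}\label{s2}

Fix $k>6$. Let $\lv=(1+|v|^2)^{1/2}$, $w=\lv^k$ and $\|g\|_k=\|wg\|_{L^\infty}$. A \emph{solution} on $[0,T]$ is a triple $(F,L,V)$ such that $L\in W^{2,\infty}$ is positive, $F\ge0$, $wF$ is essentially bounded, \eqref{BE} holds in distributions, and \eqref{BC}--\eqref{IC} hold almost everywhere. The traces are well defined; see the Appendix. A global solution is a solution on every $[0,T]$.

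Let $m=\iint F^\ini\dd x\dd v>0$. The equilibrium of mass $m$ is $(\bar F,\bar L,0)$, where $\bar F=\bar\rho\mu$ and
\begin{equation}\label{equil}
\bar\rho\bar L=m,\qquad \CM(\bar\rho-1)=\kappa(\bar L-1).
\end{equation}
There is exactly one such $\bar L>0$, because $\CM(m/L-1)-\kappa(L-1)$ is strictly decreasing and changes sign. We write $\bar J=\bar\rho/\sqrt{2\pi}$ and $f=F-\bar F$ on $(0,L(t))$. The distance to equilibrium and the free energy are
\begin{align*}
y(t)&=\|f(t)\|_k+|L(t)-\bar L|+|V(t)|,\\
\CH(t)&=\int_0^{L(t)}\!\!\int_{\R^3}\Big(F\log\frac F\mu-F+\mu\Big)\dd v\dd x+\frac{V^2+\kappa(L-1)^2}{2\CM}.
\end{align*}
The free energy is finite whenever $\|F\|_k$ is.

\begin{theorem}\label{main}
Let $k>6$, $\kappa\ge0$ and $\CM>0$. Let $L^\ini>0$ and $V^\ini\in\R$, and let $F^\ini\ge0$ have mass $m>0$ and $\|F^\ini\|_k<\infty$.
\begin{enumerate}
\item[(i)] The problem \eqref{BE}--\eqref{IC} has a global solution, which is unique on every interval $[0,T]$.
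\item[(ii)] If $\CH(0)\le H$, there are $C,\lambda>0$, depending only on $k,\kappa,\CM,m,H$, such that
\begin{equation}\label{decay}
C^{-1}\le L(t)\le C,\qquad y(t)\le Ce^{-\lambda t}y(0)\qquad\text{for all }t\ge0.
\end{equation}
\item[(iii)] Let $0<a<\frac12$, and define $y_a$ like $y$, with the weight $e^{a|v|^2}$ in place of $w$. There are $\vps_0,C,\lambda>0$, depending only on $a,\kappa,\CM,m$, such that $y_a(0)\le\vps_0$ implies $y_a(t)\le Ce^{-\lambda t}y_a(0)$ for all $t\ge0$.
\end{enumerate}
\end{theorem}

\begin{remark}
The data in {\rm(i)} and {\rm(ii)} may be discontinuous and contain vacuum. Part {\rm(iii)}, with $m=1$ and $a$ slightly above $\frac14$, is the decay estimate of \cite[Theorem 2.1]{CDL} without the hypothesis on $\partial_xF^\ini$. We do not revisit the propagation of regularity proved there for more regular data.
\end{remark}

\begin{remark}
The constants come from compactness and are not explicit. We do not claim that $k>6$ is optimal. If the piston is frozen, deleting its terms from the proofs gives {\rm(i)} and {\rm(ii)} in a fixed slab, with $\bar\rho=m/L$.
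\end{remark}

We use the following conventions. Functions of $x$ are extended by zero outside the gas. A \emph{line} is a trajectory $X(s)=x+sv_1$ carrying a velocity $v$, and an integrand along it is evaluated at $(s,X(s),v)$. We put
\[
j[g](v)=\int|u_1-v_1|g(u)\dd u .
\]
Given $v$, we split $g=g_<+g_>$, where $g_<(u)=g(u)\mathbf 1_{\lu<\delta\lv}$. The numbers $\delta,\theta\in(0,1)$ depend only on $k$ and are fixed in Lemma \ref{gain}. In Sections \ref{s3}--\ref{s5}, every solution has mass $m$ and initial free energy at most $H$, and $C$ depends only on $k,\kappa,\CM,m,H$. Further dependence is shown by subscripts.

\subsection{Key points and strategies}\mbox{}

\smallskip
\noindent$\bullet$ \emph{A free energy for the coupled system.} The work of the gas on the piston cancels part of the entropy flux through it. Hence $\CH$ decreases, and the slab cannot collapse. Since $P_1\ge0$, we also get $\dot V\ge-C$. This one-sided bound limits recollisions before any pointwise bound on $F$ is known.

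\smallskip
\noindent$\bullet$ \emph{Small dissipation gives a contraction.} On a long time window with small dissipation, $Q(F,F)$ is small in $L^1$, however large $F$ may be. The walls then force $F$ to be close to $\bar F$ in $L^1$, and the flux $j[|f|]$ across every line is small. This makes the supremum norm contract. Only boundedly many windows carry large dissipation.

\smallskip
\noindent$\bullet$ \emph{Uniqueness without derivatives.} For rough data the flux $J_1$ is merely bounded, so a small shift of the piston can change the emitted gas by a large amount in $L^1$. We therefore test the difference of two solutions against an adjoint solution. Its average over the emitted Maxwellian is Lipschitz up to two logarithms, and Newton's law, being of second order, tolerates this loss.

\section{Boundary interaction and the collision term}\label{s3}

With the usual notation $F_*=F(u)$, $F'=F(v')$, $F'_*=F(u')$, let
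\[
D=\frac14\int B(F'F'_*-FF_*)\log\frac{F'F'_*}{FF_*}\dd\omega\dd u\dd v\dd x,\qquad
E_i=\int(c_i)_+\gamma_iF\log\frac{\gamma_iF}{J_iM_i}\dd v .
\]
Both are nonnegative. For a time interval $I$, put
\[
\CD(I)=\int_I(D+E_0+E_1+V^2)\dd t,\qquad \CJ(I)=\int_I(J_0+J_1)\dd t,\qquad q(I)=\int_I\|Q(F,F)\|_{L^1_{x,v}}\dd t .
\]

\begin{proposition}\label{basic}
The mass is conserved and $\CH(t)\le H$. For all $t$ and $I$,
\begin{gather}
\CD(I)\le C,\quad C^{-1}\le L\le C,\quad |V|\le C,\quad \dot V\ge-C,\quad \iint\lv^2F\dd x\dd v\le C,\label{b1}\\
\int_\CO F(t)\dd x\dd v\le \frac{C}{\log(1/\ell)}\quad\text{whenever }\int_\CO\mu\dd x\dd v\le\ell<1,\label{b2}\\
\CJ(I)\le C\big|\log|I|\big|^{-1/2}\quad\text{and}\quad q(I)\le C\sqrt{\CD(I)}\quad\text{whenever }|I|\le\tfrac12.\label{b3}
\end{gather}
\end{proposition}

The proof uses a simple count of the molecules that cross a line.

\begin{lemma}\label{cross}
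Let $I=[t_1,t_2]$, and let $g$ be either $|f|$ or $F\mathbf 1_A(v)$ with $A\subset\R^3$ measurable. Put $g^*(x,u)=\sup_{s\in I}g(s,x+(s-t_1)u_1,u)$. For every measurable $\CO\subset\R\times\R^3$ and every line $X$,
\[
\int_\CO g^*\le\int_\CO g(t_1)+q(I)+\sum_i\int_I\int(c_i)_-\gamma_ig\dd v\dd t,\qquad \int_Ij[g]\dd s\le\int_{\CO_X}g^* .
\]
Here $\CO_X$ is the set of $(x,u)$ whose free trajectory from time $t_1$ meets $X$ during $I$.
\end{lemma}

\begin{proof}
Along a trajectory, $g$ grows at rate at most $|Q(F,F)|$, apart from jumps where the trajectory enters the gas. Integrating over trajectories gives the first bound. For the second, fix $u$ and substitute $x=X(s)-(s-t_1)u_1$, which has Jacobian $|u_1-v_1|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{basic}]
\emph{Step 1. Free energy.} By \eqref{BC}, $\int c_i\gamma_iF\dd v=0$, so mass is conserved. Since $\log(M_i/\mu)=c_iV_i+V_i^2/2+\log\sqrt{2\pi}$, we have
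\[
\int c_i\,\gamma_iF\log\frac{\gamma_iF}{\mu}\dd v=E_i+V_iP_i .
\]
By \eqref{ODE}, the last term of $\CH$ has derivative $V(P_1-P_r(V))$, while $\iint\mu=L$ has derivative $V$. Green's formula \eqref{green} therefore gives
\[
\CH(t)+\int_0^t\big\{D+E_0+E_1+V(P_r(V)-1)\big\}\dd s\le\CH(0).
\]
To justify this, apply \eqref{green} to $F^\vps\log(F^\vps/\mu)$ with $F^\vps=F+\vps\mu$. We have $Q(F,F)=Q(F^\vps,F^\vps)+O(\vps\lv^{1-k})$ and $|\log(F^\vps/\mu)|\le|\log\vps|+O(\lv^2)$. As $k>6$, we can let $\vps\to0$, using Fatou's lemma for $D$.

It follows that $|V|\le C$, and then $V(P_r(V)-1)\ge C^{-1}V^2$ and $\CD\le C$. Jensen's inequality gives $m\log(m/L)-m+L\le H$, which bounds $L$ and $1/L$. Since $P_1\ge0$, we get $\dot V\ge-C$. Finally, Young's inequality
\begin{equation}\label{young}
F\varphi\le F\log(F/G)-F+Ge^\varphi
\end{equation}
with $G=\mu$ gives the energy bound when $\varphi=|v|^2/4$, and \eqref{b2} when $\varphi=\log(1/\ell)\mathbf 1_\CO$.

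\emph{Step 2. Wall fluxes.} Let $\ell<\min(\frac12,\inf L)$, and test \eqref{green} with $v_1(1-|x-L_i(t)|/\ell)_+$. The collision term vanishes and the wall term is $\pm P_i$. By \eqref{b1}, \eqref{b2} and the Cauchy--Schwarz inequality,
\[
\int_IP_i\dd t\le C|\log\ell|^{-1/2}+C|I|/\ell .
\]
The incoming molecules alone give $P_i\ge J_i$. The choice $\ell=C^{-1}|I|^{1/2}$ proves the bound on $\CJ$.

\emph{Step 3. Collisions.} Integrating over $I$ and all other variables, set
\[
N=\int BFF_*,\qquad \tilde q=\int B|F'F'_*-FF_*|,\qquad d=\int_ID\dd t .
\]
These are finite. The inequality $(a-b)^2\le\frac12(a+b)(a-b)\log(a/b)$ gives $q(I)\le\tilde q\le2\sqrt{Nd}$. Under the measure $B\dd\omega$, the vector $(v'-u')/|v-u|$ is uniformly distributed on $\Sph$. Hence
\[
\frac N2=\int B\frac{|v_1'-u_1'|}{|v-u|}FF_*\le\int B\frac{|v_1'-u_1'|}{|v-u|}F'F'_*+\tilde q=2\pi\int Fj[F]+\tilde q .
\]
Integrate first along each line and use both parts of Lemma \ref{cross}. This gives $\int Fj[F]\le(m+q(I)+\CJ(I))^2$. Thus $N\le C(1+q(I)^2+d)$, and
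\[
q(I)^2\le Cd\,(1+q(I)^2+d).
\]
If $d$ is below a small constant, then $q(I)\le C\sqrt d$. By \eqref{b1}, $I$ splits into at most $C$ intervals of this kind.
\end{proof}

\section{$L^\infty$ estimate}\label{s4}

We prove two estimates for $y$. The first holds unconditionally.

\begin{proposition}\label{growth}
For $s\le t$ we have $y(t)\le e^{C(1+t-s)}y(s)$.
\end{proposition}

The second is a contraction up to a weak remainder. For $I=[t_1,t_2]$, let
\[
\CR(I)=\|f(t_1)\|_{L^1}+q(I)+\sum_i\int_I|J_i-\bar J|\dd t+\sup_I\big(|L-\bar L|+|V|\big).
\]

\begin{proposition}\label{contr}
There are $T\ge1$, $r_0>0$ and $\vartheta\in(0,1)$ such that, if $I=[t-2T,t]$ and $\CR(I)\le r_0$, then
\[
y(t)\le\vartheta\sup_Iy+C\CR(I).
\]
\end{proposition}

Both rest on the equation $\Tr f+\nu[F]f=\CS$, where $\CS=Q^+(F,F)-\nu[F]\bar F$. Along a line that stays in the gas during $(s_0,s)$,
\begin{equation}\label{duh}
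w|f(s)|\le e^{-\int_{s_0}^s\nu[F]}\,w|f(s_0)|+\int_{s_0}^se^{-\int_{s'}^s\nu[F]}\,w|\CS|\dd s',\qquad
\int_{s_0}^se^{-\int_{s'}^s\nu[F]}\nu[F]\dd s'\le1 .
\end{equation}
For $c_i<0$ we have $\gamma_if=(J_i-\bar J)M_i+\bar\rho\,(\mu(v-V_ie_1)-\mu)$. Hence
\begin{equation}\label{wall}
w|\gamma_if|\le C(|J_i-\bar J|+|V|)\ \text{ for }c_i<0,\qquad |J_i-\bar J|\le\int(c_i)_+|\gamma_if|\dd v+C|V| .
\end{equation}

\begin{lemma}\label{source}
Suppose $\|f\|_k\le Y$, and let $R\ge1$ and $\eta>0$. Then
\begin{align}
w|\CS|&\le Y\big(\theta\nu[F]+C\lv^{-1}+Cj[|f|_>]\big)&&\text{for all }v,\label{high}\\
w|\CS|&\le\eta Y(\nu[F]+1)+C_{R,\eta}(1+Y)j[|f|]&&\text{for }|v|\le R.\label{low}
\end{align}
\end{lemma}

\begin{proof}
We use Lemma \ref{gain}. Since $Q^+$ is symmetric and $Q^+(\bar F,\bar F)=\nu[\bar F]\bar F$,
\[
\CS=2Q^+(F_<,f_>)+Q^+(f_>,f_>)+2Q^+(f,\bar F_>)-\nu[f]\bar F .
\]
After multiplication by $w$, the first term is at most $\theta Y\nu[F_<]$. Since $w\|f_>\|_\infty\le\delta^{-k}Y$, the second is at most
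\[
CY\sqrt{\nu[|f|_>]\,j[|f|_>]}\le Y\big(\theta\nu[F_>]+\theta\nu[\bar F_>]+Cj[|f|_>]\big).
\]
The term $Y\nu[\bar F_>]$ and the last two terms of $\CS$ are bounded by $Y$ times a Gaussian. This proves \eqref{high}.

For \eqref{low}, write $\CS=Q^+(f,f)+2Q^+(f,\bar F)-\nu[f]\bar F$. The first term is at most $CY\sqrt{(\nu[F]+C_R)j[|f|]}$, and Young's inequality applies. The other two are bounded by
\[
C\int|f(u)|\big(|v-u|^{-1}+|v-u|\big)\dd u .
\]
The region $\{|u_1-v_1|\ge\vps,\ |v-u|\le1/\vps\}$ contributes at most $C_\vps j[|f|]$. Its complement contributes $o(1)Y$ as $\vps\to0$, uniformly for $|v|\le R$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{growth}]
Let $\vps\in(0,1)$, $R=1/\vps$ and $\eta=\vps$. Consider $I=[t_1,t_2]$ with $|I|\le\tau$ and $\CD(I)\le\tau$, where $\tau$ will be small depending on $\vps$. Put $Y=\sup_I\|f\|_k$ and $Z=\sup_I(|L-\bar L|+|V|)$.

If $|v|\le R$, then $\int_{\CO_X}\mu\le CR\tau$. The mass of $F_>$ is at most $C\lv^{-2}$. By Lemma \ref{cross} and Proposition \ref{basic}, as $\tau\to0$,
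\[
\int_Ij[F]\dd s=o(1)\ \text{ for }|v|\le R,\qquad \int_Ij[F_>]\dd s\le CR^{-2}+o(1)\ \text{ for }|v|>R,
\]
uniformly over lines. For $|v|\le R$ we have both $j[|f|]\le C_RY$ and $j[|f|]\le j[F]+C_R$. Also $j[|f|_>]\le j[F_>]+C$. So for small $\tau$, Lemma \ref{source} bounds the source integral in \eqref{duh} by
\begin{equation}\label{srcint}
(\theta\mathbf 1_{|v|>R}+C\vps)Y .
\end{equation}

Take an outgoing velocity at time $t\in I$ with $c_i\ge\vps$ and $|v|\le R$. For small $\tau$, its backward line meets no wall during $I$. It cannot cross the slab, because $R\tau<\inf L$. It cannot return to the piston, because $\dot V\ge-C$ gives $v_1-V(s)\ge c_1(t)-C\tau>0$ for $s\in[t_1,t]$. Thus $w|\gamma_if|\le y(t_1)+C\vps Y$ for such velocities. All other outgoing velocities contribute at most $C\vps Y$ to the integral in \eqref{wall}. Hence
\[
|J_i-\bar J|\le C(y(t_1)+Z+\vps Y)\quad\text{on }I.
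\]
Now follow an arbitrary line back to time $t_1$ or to a wall. By \eqref{duh}, \eqref{wall} and \eqref{srcint},
\[
Y\le C(y(t_1)+Z)+(\theta+C\vps)Y .
\]
Fix $\vps$ with $\theta+C\vps<1$. By \eqref{ODE} and \eqref{equil}, $Z\le y(t_1)+C\tau(Y+Z)$. After decreasing $\tau$, we obtain $Y+Z\le Cy(t_1)$. By \eqref{b1}, $[s,t]$ splits into at most $C(1+t-s)$ intervals of this kind.
\end{proof}

\begin{proof}[Proof of Proposition \ref{contr}]
Write $Y=\sup_I\|f\|_k$ and $\CR=\CR(I)$, and let $\vps\in(0,1)$. By Lemma \ref{cross} and \eqref{wall},
\[
\int_Ij[|f|]\dd s\le C_T\CR\quad\text{on every line}.
\]
Moreover $\nu[F]\ge2\pi(j[\bar F]-j[|f|])$ and $j[\bar F]\ge C^{-1}$. Choose $T$ large and then $r_0\le\vps/2$ small, both depending on $\vps$. Then $e^{-\int\nu[F]}\le\vps$ on any line that stays in the gas for a time $T$ within $I$.

Apply Lemma \ref{source} with $R=T/\vps$ and $\eta=\vps/T$. Follow a line backward from a time $s\in[t-T,t]$, for a time at most $T$. We get
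\begin{equation}\label{long}
w|f(s)|\le(\theta\mathbf 1_{|v|>R}+C\vps)Y+C_\vps(1+Y)\CR+C|J_l(s_0)-\bar J|,
\end{equation}
where the last term is present only if the line meets a wall $l$, at time $s_0$.

Insert \eqref{long} in the second inequality of \eqref{wall}. Velocities with $|v_1|<\vps$ or $|v|>R$ contribute at most $C\vps Y$. For the others, $|V|\le\vps/2$ shows that only the opposite wall can be met. Moreover $s-s_0\ge(CR)^{-1}$, so
\[
\Big|\frac{\dd v_1}{\dd s_0}\Big|=\frac{|v_1-V_l(s_0)|}{s-s_0}\le C_\vps .
\]
The last term of \eqref{long} thus contributes at most $C_\vps\int_I|J_l-\bar J|\le C_\vps\CR$. Therefore
\[
|J_i(s)-\bar J|\le C\vps Y+C_\vps(1+Y)\CR\quad\text{for a.e. }s\in[t-T,t].
\]
Using \eqref{long} again at $s=t$ gives $y(t)\le(\theta+C\vps+C_\vps\CR)Y+C_\vps\CR$. Fix $\vps$ with $\theta+C\vps<1$, and then decrease $r_0$.
\end{proof}

\section{Exponential decay}\label{s5}

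This section removes the remainder from Proposition \ref{contr}.

\begin{proposition}\label{key}
There are $n\ge1$ and $\vartheta_1\in(0,1)$ such that every solution defined on $[t-n,t+n]$ with $\CD([t-n,t+n])\le1/n$ satisfies
\[
y(t)\le\vartheta_1\sup_{[t-n,t]}y .
\]
\end{proposition}

We need three lemmas. In the first, the functions are defined on intervals that exhaust $\R$, and $c_i$, $M_i$ refer to the $n$-th domain.

\begin{lemma}\label{flight}
Let $L^n\to L_*>0$ and $\dot L^n\to0$ locally uniformly. Suppose $\Tr g^n=\sigma^n$ in $0<x<L^n(t)$. Let $a_i^n(t)$ be bounded in $L^1_{\rm loc}$, and assume that for every bounded interval $I$,
\[
\int_I\|\sigma^n\|_{L^1}\dd t+\sum_i\int_I\int|c_i|\,|\gamma_ig^n-a_i^nM_i|\dd v\dd t\to0 .
\]
Then, along a subsequence, $a_0^n$ and $a_1^n$ converge in $L^1_{\rm loc}$ to the same constant $a$. Moreover, for every $t$ and $\vps>0$,
\[
\int_0^{L^n(t)}\!\!\int_{|v_1|>\vps}|g^n(t)-\sqrt{2\pi}\,a\mu|\dd v\dd x\to0 .
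\]
\end{lemma}

\begin{proof}
The line leaving $x=0$ at time $s$ with $v_1\in(1,2)$ reaches the piston at the time $s'$ given by $L^n(s')=(s'-s)v_1$. For fixed $v_1$ we have $v_1\dd s=c_1\dd s'$. Integrate the equation along these lines, and then in $v_2,v_3$. Since $M_1\to M_0$, this gives
\[
\int_I\int_1^2|a_0^n(s)-a_1^n(s')|\dd v_1\dd s\to0 .
\]
Now use $s'$ as a variable in place of $v_1$. The Jacobian is bounded above and below, so $a_0^n(s)-a_1^n(s')\to0$ locally in $L^1$ on the strip $0.6L_*<s'-s<0.9L_*$. On any rectangle in this strip, both functions therefore differ by $o(1)$ in $L^1$ from a common bounded constant. Overlapping rectangles cover the strip, which proves the first claim. For the second, follow the lines with $|v_1|>\vps$ back to a wall. For large $n$ this takes a time at most $2L_*/\vps$.
\end{proof}

\begin{lemma}\label{small}
Let $(F^n,L^n,V^n)$ be solutions on $[-n,n]$ with $\CD^n([-n,n])\to0$. Then, along a subsequence, $\CR^n(I)\to0$ for every bounded interval $I$.
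\end{lemma}

\begin{proof}
By \eqref{b3}, $q^n(I)\to0$ and $J_i^n$ is bounded in $L^1_{\rm loc}$. From $\int(V^n)^2\to0$ and $\dot V^n\ge-C$ we get $V^n\to0$ locally uniformly. Along a subsequence, $L^n$ thus tends to a constant $L_*>0$. Pinsker's inequality gives
\[
\int|c_i|\,|\gamma_iF-J_iM_i|\dd v\le\sqrt{2J_iE_i}.
\]
So Lemma \ref{flight} applies with $a_i^n=J_i^n$. By \eqref{b2}, the mass in $|v_1|\le\vps$ is uniformly small. Hence $\|F^n(t)-\sqrt{2\pi}\,a\mu\|_{L^1}\to0$ for every $t$, and $\sqrt{2\pi}\,aL_*=m$.

It remains to identify $L_*$. Inequality \eqref{young} with $G=J_1M_1$ and $\varphi=c_1^2/4$ gives $\int(c_1)_+^3\gamma_1F\dd v\le C(E_1+J_1)$. Splitting at $c_1=A$, we get
\[
|P_1-\sqrt{2\pi}J_1|\le\int(c_1)_+^2|\gamma_1F-J_1M_1|\dd v\le A\sqrt{2J_1E_1}+\frac CA(E_1+J_1).
\]
Thus $P_1^n\to\sqrt{2\pi}\,a$ in $L^1_{\rm loc}$. Integrating \eqref{ODE} over $[0,1]$ yields $\CM(\sqrt{2\pi}\,a-1)=\kappa(L_*-1)$. By \eqref{equil}, $L_*=\bar L$ and $a=\bar J$.
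\end{proof}

Next let $\bar\nu=\nu[\bar F]$ and $\CK g=2Q^+(\bar F,g)-\nu[g]\bar F$. The linearized problem is posed on $0<x<\bar L$, with $c_0=-v_1$ and $c_1=v_1$. Its unknowns are $g(t,x,v)$ and functions $b_0,b_1,\xi,\zeta$ of $t$. Writing
\[
h_0=\gamma_0g-\sqrt{2\pi}\,b_0\mu,\qquad h_1=\gamma_1g-\sqrt{2\pi}\,b_1\mu-\zeta v_1\bar F,
\]
it reads
\begin{equation}\label{lin}
\left\{\begin{aligned}
&\Tr g+\bar\nu g=\CK g,\qquad \iint g\dd x\dd v=-\bar\rho\,\xi,\\
&h_i=0\ \text{ for }c_i<0,\qquad \int v_1h_i\dd v=0,\\
&\dot\xi=\zeta,\qquad \dot\zeta=-\kappa\xi-\CM\Big(P_r'(0)\zeta-\int v_1^2\gamma_1g\dd v\Big).
\end{aligned}\right.
\end{equation}

\begin{lemma}\label{liouville}
A solution of \eqref{lin} on $t\le0$ for which $\|g\|_k$, $b_i$, $\xi$, $\zeta$ are bounded is zero.
\end{lemma}

\begin{proof}
We first show that $g$ has Gaussian tails. Let $\Phi=e^{-|v|^2/3}$, and take $R,\theta_1$ from Lemma \ref{barrier}. Choose $A$ so that $|g|\le A\Phi$ for $|v|\le R$ and on the incoming boundary. Let $\beta\ge0$ be the least number with $|g|\le A\Phi+\beta/w$ on $t\le0$. For $|v|>R$, Duhamel's formula back to a wall gives $|g|\le A\Phi+\theta_1\beta/w$. Hence $\beta=0$.

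The energy $\CE=\iint g^2/\bar F+(\zeta^2+\kappa\xi^2)/\CM$ is therefore bounded. At the piston,
\[
\int v_1\frac{(\gamma_1g)^2}{\bar F}\dd v=\int|v_1|\frac{h_1^2}{\bar F}\dd v+2\zeta\int v_1^2\gamma_1g\dd v .
\]
The last term cancels with the piston equation. With $\varphi=g/\bar F$, we obtain
\[
\dot\CE+\frac12\int B\bar F\bar F_*(\varphi'+\varphi'_*-\varphi-\varphi_*)^2+\sum_i\int|v_1|\frac{h_i^2}{\bar F}\dd v+2P_r'(0)\zeta^2=0 .
\]
So the dissipation terms are integrable on $t\le0$. By the Cauchy--Schwarz inequality, the collision term dominates $C^{-1}\|\CK g-\bar\nu g\|_{L^1}^2$.

Now translate the solution by times $t_n\to-\infty$. As $\zeta$ is Lipschitz, its translates tend to zero locally uniformly. Along a subsequence, those of $\xi$ tend to a constant $\xi_*$. Lemma \ref{flight} applies with fixed walls and $a_i^n=b_i(t_n+\cdot)$. It gives $g(t_n)\to\sqrt{2\pi}\,a\mu$ in $L^1$, and the translates of $\int v_1^2\gamma_1g\dd v$ tend to $\sqrt{2\pi}\,a$. The piston equation and the mass constraint become
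\[
\kappa\xi_*=\CM\sqrt{2\pi}\,a,\qquad \sqrt{2\pi}\,a\bar L=-\bar\rho\,\xi_* .
\]
Thus $a=\xi_*=0$, and the Gaussian bound gives $\CE(t_n)\to0$. Since $\CE$ is nonincreasing, $\CE\equiv0$. So $g=0$ and $\zeta=0$, and then \eqref{lin} gives $\xi=b_i=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Let $\vartheta_1=(1+\vartheta)/2$ and $I=[-2T,0]$, with $\vartheta,T$ from Proposition \ref{contr}. If no $n$ works, there are solutions on $[-n,n]$ such that
\[
\CD^n([-n,n])\le1/n,\qquad y^n(0)>\vartheta_1\vps_n,\quad\text{where }\vps_n=\sup_{[-n,0]}y^n>0 .
\]
We pass to subsequences freely. Lemma \ref{small} gives $\CR^n(I)\to0$, and then Proposition \ref{contr} gives
\begin{equation}\label{absurd}
(\vartheta_1-\vartheta)\vps_n\le C\CR^n(I).
\end{equation}
In particular $\vps_n\to0$. We will contradict \eqref{absurd} by showing that $\CR^n(I)=o(\vps_n)$.

On $[-n,0]$, the functions
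\[
(g^n,b_i^n,\xi^n,\zeta^n)=\vps_n^{-1}\big(f^n,\ J_i^n-\bar J,\ L^n-\bar L,\ V^n\big)
\]
are bounded, with $\|g^n\|_k\le1$, and $\xi^n,\zeta^n$ are uniformly Lipschitz. Moreover,
\[
\Tr g^n+\bar\nu g^n=\sigma^n:=\CK g^n+\vps_nQ(g^n,g^n).
\]
Take weak-$*$ limits of $g^n$, of its traces and of $b_i^n$, and locally uniform limits of $\xi^n,\zeta^n$. Formula \eqref{green} passes to the limit and identifies the traces. Expanding \eqref{BC}, \eqref{ODE} and the mass constraint to first order shows that the limit solves \eqref{lin}. By Lemma \ref{liouville} it is zero.

The convergence is in fact strong. By \eqref{carl}, $\CK$ has a kernel bounded by $C(|v-u|^{-1}+|v-u|)$, and $|\CK g^n|\le C\lv^{1-k}$. Lemma \ref{aver} and dominated convergence show that $\sigma^n\to0$ in $L^1$ over bounded time intervals.

Next fix $\vps>0$. Follow each outgoing line with $\vps<|v_1|<1/\vps$ from wall $i$ back to the opposite wall, which it meets at a time $s$. Duhamel's formula gives
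\[
b_i^n(t)=\sqrt{2\pi}\int_{\vps<|v_1|<1/\vps}(c_i)_+e^{-\bar\nu(t-s)}b^n_{1-i}(s)\,\mu\dd v+O(\vps)+o(1),
\]
where $o(1)$ tends to zero in $L^1_{\rm loc}$. Use $s$ as a variable in place of $v_1$. The integral then pairs $b^n_{1-i}$ with a kernel that converges in $L^1(\mathrm ds)$, so it tends to zero boundedly. Thus $b_i^n\to0$ in $L^1_{\rm loc}$.

A second use of Duhamel's formula gives $\|g^n(t)\|_{L^1}\to0$ for every $t\le0$. Since $\|g^n\|_k\le1$, it follows that $q^n(I)/\vps_n=\int_I\|\sigma^n-\bar\nu g^n\|_{L^1}\dd t\to0$. Hence $\CR^n(I)=o(\vps_n)$.
\end{proof}

\section{Uniqueness}\label{s6}

\begin{proposition}\label{uniq}
Two solutions $(F,L,V)$ and $(\tilde F,\tilde L,\tilde V)$ with the same initial data coincide.
\end{proposition}

In this section, constants depend on the bounds of the two solutions over a given compact time interval. It suffices to prove the claim on $[0,T]$, where $T\le1$ is small depending only on these bounds. Put
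\[
S=\tfrac12(F+\tilde F),\qquad U=F-\tilde F,\qquad \ell(t)=\int_0^t|V-\tilde V|\dd s,\qquad \hat L=L+\ell,\qquad \hat V=V+\dot\ell .
\]
We take $S$ to be Borel, with $0\le S\le C/w$ everywhere. The function $\dot\ell$ is Lipschitz and vanishes at $0$, so $\dot\ell^2\le C\ell$. Hence $\hat V$ is Lipschitz and
\begin{equation}\label{gap}
0\le\hat L-L,\ \hat L-\tilde L\le2\ell,\qquad |\hat V-V|,\ |\hat V-\tilde V|\le2\dot\ell\le C\sqrt\ell .
\end{equation}
Let $\hat c_i,\hat M_i$ refer to the domain $0<x<\hat L(t)$. Fix $t_*\in(0,T]$ and a Borel function $\phi$ with $|\phi|\le C\lv^2$. On this domain we consider the adjoint problem
\begin{equation}\label{adj}
\left\{\begin{aligned}
&-\Tr\psi+\nu[S]\psi=\CA\psi+\phi,\qquad \psi(t_*)=0,\\
&\gamma_i\psi=\Psi_i(t):=\int(\hat c_i)_-\hat M_i\,\gamma_i\psi\dd v\quad\text{for }\hat c_i\ge0,
\end{aligned}\right.
\end{equation}
where $\CA\psi(v)=\iint BS(u)\{\psi(v')+\psi(u')-\psi(u)\}\dd\omega\dd u$.

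\begin{lemma}\label{dual}
Problem \eqref{adj} has a solution along every forward line, with $|\psi|\le C(t_*-t)\lv^2$. It satisfies
\begin{equation}\label{duality}
\int_0^{t_*}\!\!\iint U\phi=\tilde\CB-\CB,\qquad \CB=\int_0^{t_*}\!\!\int c_1\,\gamma_1F\,\psi(t,L(t),v)\dd v\dd t,
\end{equation}
where $\tilde\CB$ is the same expression for the second solution.
\end{lemma}

\begin{proof}
Let $\varphi=1+|v-W(t,x)e_1|^2$, where $W$ is affine in $x$ with $W(t,0)=2$ and $W(t,\hat L)=\hat V-2$. On wall $i$ we have $\varphi=1+(\hat c_i+2)^2+v_2^2+v_3^2$. So $\varphi\ge5$ for $\hat c_i\ge0$, whereas
\[
\int(\hat c_i)_-\hat M_i\,\varphi\dd v=9-2\sqrt{2\pi}<5 .
\]
Let $\CA^+$ be $\CA$ with all signs positive. Since $\varphi$ is a collision invariant and $k>6$,
\[
\CA^+\varphi-\nu[S]\varphi=2\nu[S\varphi]\le C\lv .
\]
This is the dual form of the cancellation in \cite{DB}. Also $|\Tr\varphi|\le C\varphi$. For large $A$, the function $A(e^{A(t_*-t)}-1)\varphi$ is thus a supersolution of \eqref{adj} with $\CA^+,|\phi|$ in place of $\CA,\phi$.

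Expand Duhamel's formula in the number of collisions and reflections. By induction, the supersolution bounds every partial sum of absolute values. The series therefore converges and defines $\psi$.

Apply \eqref{green} to $F\psi$ and to $\tilde F\psi$, each in its own gas domain, and subtract. The terms at the fixed wall vanish by \eqref{BC} and \eqref{adj}. The collision terms cancel, since
\[
\int\{Q(F,F)-Q(\tilde F,\tilde F)\}\psi\dd v=\int U(\CA\psi-\nu[S]\psi)\dd v .
\]
All integrands are $O(\lv^{3-k})$, and what remains is \eqref{duality}.
\end{proof}

From now on $\phi=\phi_1(t,x)v_1+\phi_2(t,x)v_1^2$ with bounded coefficients. We write $v=(p,v_\perp)$, and let $\Lambda\ge1$ be a free parameter. No constant depends on $\Lambda$ or $t_*$. We will use
\begin{equation}\label{log}
\int_0^1\min(1,h/r)\dd r\le\Lambda h+e^{-\Lambda}.
\end{equation}

\begin{lemma}\label{aux}
{\rm(a)} Let $X,X'$ be segments of lines in $x\ge0$ over the same time interval, with velocities $(p,v_\perp)$, $(p',v_\perp)$ and with $|X-X'|\le d$. Let $\tau$ be the time that $X$ spends within distance $d$ of $L$ or $\tilde L$. Then
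\[
\Big|\int_X\nu[S]\dd s-\int_{X'}\nu[S]\dd s\Big|\le C\lv\big(\Lambda(d+\tau)+e^{-\Lambda}\big).
\]
{\rm(b)} If $|\chi|+|\nabla\chi|\le Ce^{-|v_\perp|^2/4}$, then for each $(t,x)$ the function
\[
p\mapsto\int\chi(v_\perp)\,(\CA\psi+\phi)(t,x,p,v_\perp)\dd v_\perp
\]
is locally Lipschitz. It and its derivative are bounded by $C\langle p\rangle^3$.
\end{lemma}

\begin{proof}
(a) Let $\sigma(u)=\int S(s,X(s),u)\dd s$, and define $\sigma'$ likewise. Integrate \eqref{green} for $S$ over the region between the segments. The two ends and the collision term contribute $O(d)$, and the pistons contribute $O(\tau)$. More precisely,
\[
|(u_1-p)\sigma-(u_1-p')\sigma'|\le C(d+\tau)\lu^{1-k}.
\]
The length of the time interval times $|p-p'|$ is at most $2d$, so $|p-p'|\sigma'\le Cd\lu^{-k}$. It follows that
\[
|\sigma-\sigma'|\le C\lu^{1-k}\min\Big(1,\frac{d+\tau}{|u_1-p|}\Big).
\]
Multiply by $2\pi|v-u|$, integrate in $u$ and use \eqref{log}. Changing $p$ to $p'$ in the factor $|v-u|$ costs only $Cd$.

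(b) The terms $\phi$ and $\nu[S\psi]$ are locally Lipschitz in $v$, with the required bounds. The terms $\psi(v')$ and $\psi(u')$ have the same integral against $B\dd\omega$. For fixed $u$ and $\omega$, the function $\Theta(v)=B\psi(u')$ depends on $v$ only through $v\cdot\omega$, and $|\Theta|\le C\lu^3\lv^3$. In distributions,
\[
\partial_p\Theta=\omega_1|\omega_\perp|^{-2}\,\omega_\perp\cdot\nabla_{v_\perp}\Theta .
\]
Move the derivative onto $\chi$. The resulting bound $C|\omega_\perp|^{-1}\lu^3\langle p\rangle^3$ is integrable against $S(u)\dd\omega\dd u$.
\end{proof}

Let $x_0>0$ satisfy $2x_0\le\min(L,\tilde L)$. For $z=(t,x)$ with $0\le t\le t_*$ and $x_0\le x\le\hat L(t)$, define
\[
\Psi(z)=\int(\hat c_1)_-\hat M_1\,\psi(t,x,v)\dd v,\qquad \Gamma(t)=\Lambda+\Lambda^2(t_*-t).
\]
In particular $\Psi(t,\hat L(t))=\Psi_1(t)$.

\begin{lemma}\label{reg}
If $T$ is small, then $|\Psi(z)-\Psi(z')|\le C\Gamma(t)\big(|z-z'|+e^{-\Lambda}\big)$ whenever $t\le t'$.
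\end{lemma}

\begin{proof}
Let $K$ be the best constant in this inequality. It is finite because $\Psi$ is bounded. Put $h=|z-z'|$ and $h_\Lambda=h+e^{-\Lambda}$.

\emph{Step 1. Geometry and attenuation.} Write $p=\hat V(t)-c$. Then $\Psi(z)$ is the average of $\psi(z,v)$ for the measure
\[
\dd\mathsf m=(2\pi)^{-1}c\,e^{-(c^2+|v_\perp|^2)/2}\dd c\dd v_\perp,\qquad c>0 .
\]
The line $X$ issued from $z$ avoids the piston during $(t,s]$ exactly when $c>c_*(z,s)$, where
\[
c_*(z,s)=\sup_{t<s'\le s}\frac{r(z,s')_+}{s'-t},\qquad r(z,s')=x+(s'-t)\hat V(t)-\hat L(s').
\]
We set $c_*=0$ for $s\le t$. Now $r\le C(s'-t)^2$ and $|\nabla_zr|\le C$. So each function $r_+^2/(s'-t)^2$ has bounded gradient in $z$, and
\begin{equation}\label{cstar}
c_*\le CT,\qquad |c_*(z,s)^2-c_*(z',s)^2|\le Ch .
\end{equation}

Let $\CN(z,v,s)=\int_t^s\nu[S]$ along $X$. Clearly $|\nabla_{v_\perp}\CN|\le C$. Below we compare $X$ with a line from $z'$ that has the same $v_\perp$ and stays within $d=C\langle p\rangle h$ of $X$ up to a common final time. For fixed $s'$, the slopes $p$ for which $X(s')$ is within $d$ of $L(s')$ or $\tilde L(s')$ have Gaussian measure at most $C\min(1,h/(s'-t))$. By \eqref{log}, the Gaussian average of the time $\tau$ in Lemma \ref{aux}(a) is at most $C\Lambda h_\Lambda$. The interval $[t,t']$ adds $C\lv h$ to $\CN$. The two attenuations therefore satisfy
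\begin{equation}\label{atten}
\int|\CN-\CN'|\,\lv^3\dd\mathsf m\le C\Lambda^2h_\Lambda .
\end{equation}

Duhamel's formula splits $\Psi$ into three parts, which come from the source, the fixed wall and the piston.

\emph{Step 2. The source.} This part is
\[
\int_t^{t_*}\!\!\int\mathbf 1_{c>c_*(z,s)}\mathbf 1_{X(s)>0}\,e^{-\CN(z,v,s)}(\CA\psi+\phi)(s,X(s),v)\dd\mathsf m\dd s .
\]
Times with $s-t\le C_0h_\Lambda$, for a large constant $C_0$, contribute $O(h_\Lambda)$ for both $z$ and $z'$. For any other $s$, pair $c$ with the value $c'$ for which the lines from $z$ and $z'$ meet at time $s$. The map $c\mapsto c'$ is affine, and
\[
|c'-c|+|p'-p|\le\frac{C\langle c\rangle h}{s-t},\qquad \Big|\frac{\dd c'}{\dd c}-1\Big|\le\frac{Ch}{s-t}.
\]
Both integrands are now evaluated at the same point $(s,X(s))$. Three things differ.
\begin{itemize}
\item The weight, the Jacobian and the indicator of $c>c_*$. By \eqref{cstar}, these cost $Ch/(s-t)$.
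\item The argument $p$ of $\CA\psi+\phi$. By Lemma \ref{aux}(b) with $\chi=e^{-|v_\perp|^2/2-\CN}$, this costs $Ch/(s-t)$.
\item The attenuation. By \eqref{atten}, this costs $C\Lambda^2h_\Lambda$.
\end{itemize}
Integration in $s$ gives $C\Gamma(t)h_\Lambda$.

\emph{Step 3. The fixed wall.} For small $T$, lines that reach $x=0$ are too fast to meet the piston first. Use the arrival time $s$ as a variable. This part becomes
\[
\frac1{2\pi}\int_t^{t_*}\Psi_0(s)\,\frac{x\,c\,e^{-c^2/2}}{(s-t)^2}\int e^{-|v_\perp|^2/2-\CN(z,v,s)}\dd v_\perp\dd s,\qquad c=\hat V(t)+\frac x{s-t}.
\]
Since $x\ge x_0$, the fraction, extended by zero to $s\le t$, is Lipschitz in $z$. We compare lines that meet at $(s,0)$. As $|\Psi_0(s)|\le C(t_*-t)$, \eqref{atten} bounds the difference by $C\Gamma(t)h_\Lambda$.

\emph{Step 4. The piston.} Let $s_e(z,c)$ be the first time at which $c_*(z,\cdot)$ reaches $c$, or $t_*$ if that is earlier. Since $\Psi_1(t_*)=0$, this part is
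\[
\int_{c\le CT}e^{-\CN(z,v,s_e)}\Psi_1(s_e)\dd\mathsf m .
\]
We compare lines with equal $c$. By Fubini's theorem and \eqref{cstar},
\[
\int_0^\infty|s_e(z,c)-s_e(z',c)|\,c\dd c=\frac12\int_0^{t_*}|c_*(z,s)^2-c_*(z',s)^2|\dd s\le CTh .
\]
Since $\Gamma$ is decreasing, the change in $\Psi_1(s_e)$ costs at most $CTK\Gamma(t)h_\Lambda$. The change in attenuation costs $C\Gamma(t)h_\Lambda$, by \eqref{atten}, the last display and $|\Psi_1(s_e)|\le C(t_*-t)$.

Altogether $K\le C+CTK$, so $K\le C$ for small $T$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{uniq}]
We first estimate $\CB$. The incoming velocities contribute
\[
-J_1(t)\big\{\Psi(t,L(t))+O(T\dot\ell)\big\}=-J_1(t)\Psi_1(t)+O\big(\Gamma(t)(\ell+e^{-\Lambda})+T\dot\ell\big),
\]
by \eqref{gap} and Lemma \ref{reg}.

For an outgoing velocity, \eqref{gap} shows that the forward line from $(t,L(t))$ satisfies
\[
\hat L(s)-X(s)\le2\ell(t)-(s-t)\big(c_1-2\dot\ell(t)\big)+C(s-t)^2 .
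\]
If $c_1\ge C_1\sqrt{\ell(t)}$ with $C_1$ large, the line reaches $\hat L$, or the time $t_*$, within a time $8\ell(t)/c_1$. Along it, $\psi$ changes at rate $O(\lv^3)$. By Lemma \ref{reg},
\[
|\psi(t,L(t),v)-\Psi_1(t)|\le C\lv^3\ell/c_1+C\Gamma(t)\big(\ell/c_1+e^{-\Lambda}\big).
\]
The velocities with $0<c_1<C_1\sqrt\ell$ contribute $O(\ell)$. So the outgoing part is $J_1\Psi_1+O(\Gamma(t)(\ell+e^{-\Lambda}))$. The leading terms cancel, and the same argument applies to $\tilde\CB$. Thus
\begin{equation}\label{Best}
|\CB|+|\tilde\CB|\le C\int_0^{t_*}\Gamma(t)\big(\ell(t)+e^{-\Lambda}\big)\dd t+CT\ell(t_*).
\end{equation}

Next let $\varrho(x)=\min(1,x/x_0)$. Test \eqref{green} with $\varrho v_1$, and eliminate $P_1$ by means of \eqref{ODE}. Subtracting the identities for the two solutions gives
\[
(V-\tilde V)(t)=-\CM\iint\varrho v_1U(t)+\CM\int_0^t\!\!\iint\varrho'v_1^2U+O(\ell(t)).
\]
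Multiply by $\operatorname{sgn}(V-\tilde V)(t)$ and integrate over $[0,t_*]$. We obtain
\[
\ell(t_*)\le\int_0^{t_*}\!\!\iint U\phi+CT\ell(t_*)
\]
for some $\phi=\phi_1v_1+\phi_2v_1^2$ with $|\phi_1|+|\phi_2|\le C$. For small $T$, \eqref{duality} and \eqref{Best} now give
\[
\ell(t_*)\le C\int_0^{t_*}\big(\Lambda+\Lambda^2(t_*-t)\big)\big(\ell(t)+e^{-\Lambda}\big)\dd t\qquad\text{for all }t_*\le T .
\]
Choose $A$ with $C(A^{-1}+A^{-2})\le\frac12$. The quantity $\sup_te^{-A\Lambda t}(\ell(t)+e^{-\Lambda})$ is then at most $e^{-\Lambda}$ plus half of itself. Hence $\ell(t)\le2e^{-\Lambda(1-At)}$. Letting $\Lambda\to\infty$ gives $\ell=0$ for $t<\min(T,1/A)$.

On this interval $\hat L=L=\tilde L$, so $\CB=\tilde\CB=0$ for every $\phi$ allowed in Lemma \ref{dual}. By \eqref{duality}, $U=0$.
\end{proof}

\section{The global existence}\label{s7}

\begin{theorem}\label{local}
Under the hypotheses of Theorem \ref{main}, there is a solution on some interval $[0,\tau]$. The time $\tau>0$ depends only on $k,\kappa,\CM$ and on upper bounds for $\|F^\ini\|_k$, $|V^\ini|$, $L^\ini$ and $1/L^\ini$.
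\end{theorem}

\begin{proof}
\emph{Step 1. A delayed problem.} For $h>0$, put $G(t)=F(t-h)$ and solve
\begin{gather*}
\Tr F+\nu[G]F=Q^+(G,G),\qquad \gamma_iF=J_i(t-h)M_i(t)\ \text{ for }c_i<0,\\
\dot L=V,\qquad\dot V=-\kappa(L-1)-\CM\big(P_r(V)-P_1(t-h)\big),
\end{gather*}
with the data \eqref{IC}. Delayed quantities are zero for $t<h$. On each successive interval of length $h$, we first solve the ordinary differential equation and then integrate along lines. This gives $F\ge0$.

\emph{Step 2. Uniform bounds.} Let $K_0=\|F^\ini\|_k$, and suppose that the delayed quantities satisfy $\|G\|_k\le K$, traces included, and $J_i\le J_*$. For $t\le\tau$, with $\tau$ small depending on $K$, we have
\[
|V|\le|V^\ini|+1,\qquad \tfrac12L^\ini\le L\le2L^\ini,\qquad |\dot V|\le C(1+K).
\]
By Lemma \ref{gain}(c) and Duhamel's formula,
\[
\|F\|_k\le K_0+C_1J_*+\theta K+CK^2\tau,
\]
where $C_1$ depends only on $k$ and $|V^\ini|$. For small $\tau$, outgoing lines with $c_i\ge\vps$ and $|v|\le1/\vps$ go back to time $0$ without meeting a wall. Along them $wQ^+(G,G)\le C_\vps K^2$. Enlarging $C_1$, we get
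\[
J_i\le C_1(K_0+C_\vps K^2\tau+\vps K).
\]
Choose $J_*=C_1(K_0+2)$, $K=(K_0+C_1J_*+1)/(1-\theta)$, $\vps=1/K$, and finally $\tau$ small. Then $\|F\|_k\le K$ and $J_i\le J_*$. By induction these bounds hold on $[0,\tau]$ for every $h$.

\emph{Step 3. Convergence.} Along a sequence $h\to0$, the pairs $(L^h,V^h)$ converge uniformly, and $F^h$ and its traces converge weak-$*$. By Lemma \ref{aver}, the velocity averages of $F^h$ converge strongly, and hence so do those of $G^h$. Thus $\nu[G^h]F^h\rightharpoonup\nu[F]F$.

For $\varphi\in C_c(\R^3)$, we have $\int Q^+(G,G)\varphi\dd v=\iint G(v)G(u)\Phi(v,u)\dd v\dd u$ with $\Phi=\int B\varphi(v')\dd\omega$. We can approximate $\Phi$ in $L^1(w(v)^{-1}w(u)^{-1}\dd v\dd u)$ by finite sums of products. So $Q^+(G^h,G^h)\rightharpoonup Q^+(F,F)$.

Formula \eqref{green} passes to the limit and identifies the initial value and the traces. The quantities $J_i$ and $P_1$ are linear in the traces, with uniformly convergent coefficients. Hence \eqref{BC} and \eqref{ODE} hold in the limit.
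\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(i) By Propositions \ref{basic} and \ref{growth}, the quantities that determine $\tau$ in Theorem \ref{local} stay bounded on bounded time intervals. So the solution extends to $[0,\infty)$. It is unique by Proposition \ref{uniq}.

(ii) The bounds on $L$ are in \eqref{b1}. Take $n,\vartheta_1$ from Proposition \ref{key}, and let $Y_l$ be the supremum of $y$ over $[ln,(l+1)n]$. Proposition \ref{growth} gives $Y_0\le Cy(0)$ and $Y_l\le CY_{l-1}$.

If $l\ge1$ and $\CD([(l-1)n,(l+2)n])\le1/n$, then Proposition \ref{key} gives $Y_l\le\vartheta_1\max(Y_{l-1},Y_l)$. This means that $Y_l\le\vartheta_1Y_{l-1}$. By \eqref{b1}, the condition on $\CD$ fails for at most $3nC$ indices $l$. Therefore $Y_l\le C\vartheta_1^l\,y(0)$, which is \eqref{decay}.

(iii) Take $k=7$, $\Phi=e^{-a|v|^2}$ and $\vps=y_a(0)\le1$. Then $\CH(0)\le C$, and (ii) gives $y(t)\le C\vps e^{-\lambda t}$. Let $R,\theta_1$ be as in Lemma \ref{barrier}, and decrease $\lambda$ so that $\lambda\le\frac13(1-\theta_1)\bar\nu$.

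For a suitable $A=C\vps$, we have $|f|\le Ae^{-\lambda t}\Phi$ at $t=0$, on the incoming boundary, and for $|v|\le R$. Let $\beta\in[0,C\vps]$ be the least number with $|f|\le e^{-\lambda t}(A\Phi+\beta/w)$ for all $t\ge0$. We have $Q^+(\Phi,\Phi)=\nu[\Phi]\Phi$, $\Phi\le C/w$ and $Q^+(1/w,1/w)\le C\bar\nu/w$. So for $|v|>R$,
\[
\big|\Tr f+\bar\nu f\big|=|\CK f+Q(f,f)|\le(\theta_1+C\vps)\,\bar\nu\,e^{-\lambda t}(A\Phi+\beta/w).
\]
For small $\vps$, the ratio $(\theta_1+C\vps)\bar\nu/(\bar\nu-\lambda)$ is at most some $\theta_2<1$. Duhamel's formula for $e^{\lambda t}f$ then gives $|f|\le e^{-\lambda t}(A\Phi+\theta_2\beta/w)$. Hence $\beta=0$, as required.
\end{proof}

\section{Appendix}

We first recall the meaning of traces. Let $L\in C^1$ be positive. Suppose that $g$ and $\sigma=\Tr g$ are bounded in the gas, locally in $v$. By Sard's theorem, almost every line is nowhere tangent to a wall, so it has locally finitely many pieces inside the gas. We use the representative of $g$ that is absolutely continuous on the pieces of almost every line. It has values at each fixed time, on each fixed line, and on the walls, and these obey the same bounds as $g$.

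A line that meets wall $i$ at time $t$ has intercept $L_i(t)-tv_1$, and this change of variable has Jacobian $|c_i|$. So the extension of $g$ by zero satisfies
\begin{equation}\label{green}
\Tr g=\sigma-\sum_ic_i\,\gamma_ig\ \delta_{x=L_i(t)} .
\end{equation}
The chain and product rules hold along lines.

Next, put $G(\omega)=\int_0^\infty g(v+r\omega)r\dd r$, and define $\tilde G$ in the same way from $h$. Splitting $u-v$ into its components along and orthogonal to $\omega$ gives Carleman's formula
\begin{equation}\label{carl}
Q^+(g,h)(v)=2\int_{\Sph}\int_{\Sph\cap\omega^\perp}G(\omega)\tilde G(e)\dd e\dd\omega=2\int\frac{g(u)}{|u-v|}\Big(\int_{v+(u-v)^\perp}h\Big)\dd u .
\end{equation}
In particular, $Q^+$ is symmetric. Parts (a) and (b) of the next lemma, with their proofs, come from \cite[Lemma 4.1]{Zhu}.

\begin{lemma}\label{gain}
There are $\delta\in(0,\frac12)$ and $\theta\in(0,1)$, depending only on $k$, such that the following hold at each $v$ for $g,h\ge0$.
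\begin{enumerate}
\item[(a)] $Q^+(g,g)\le C\|g\|_\infty\sqrt{\nu[g]\,j[g]}$.
\item[(b)] $Q^+(g_<,h_<)=0$ and $2wQ^+(g_<,h)\le\theta\|h\|_k\,\nu[g_<]$.
\item[(c)] $wQ^+(g,g)\le\theta\|g\|_k\,\nu[g]+C\|g\|_k^2\le C\lv\|g\|_k^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\rho(\omega)=\int_0^\infty g(v+r\omega)r^3\dd r$. Then $G^2\le\|g\|_\infty\rho$, $\nu[g]=2\pi\int\rho$ and $j[g]=\int|\omega_1|\rho$. By symmetry we may restrict \eqref{carl} to $|e_1|\le|\omega_1|$, at the cost of a factor $2$. For fixed $\omega$, this set of $e$ has length at most $C|\omega_1|$. The Cauchy--Schwarz inequality gives (a).

(b) The first claim follows from $\langle v'\rangle^2+\langle u'\rangle^2\ge\lv^2$. Suppose $\langle v+r\omega\rangle<\delta\lv$ and $e\perp\omega$. Then $r\ge(1-\delta)\lv$ and $|v\cdot e|\le\delta\lv$, so $\langle v+se\rangle^2\ge(1-\delta)(\lv^2+s^2)$. Therefore
\[
w(v)\tilde G(e)\le\frac{\|h\|_k\,r^2}{(k-2)(1-\delta)^{k/2+2}} .
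\]
By \eqref{carl}, (b) holds with $\theta=4(k-2)^{-1}(1-\delta)^{-k/2-2}$. Since $k>6$, we have $\theta<1$ for small $\delta$.

(c) Write $Q^+(g,g)=2Q^+(g_<,g_>)+Q^+(g_>,g_>)$. Apply (b) to the first term and (a) to the second, using $w\|g_>\|_\infty\le\delta^{-k}\|g\|_k$ and $j[g_>]\le\nu[g_>]\le C\|g\|_k$.
\end{proof}

The next lemma combines Grad's Gaussian estimate with the polynomial estimate used in \cite{GMM}.

\begin{lemma}\label{barrier}
Let $\Phi=e^{-a|v|^2}$ with $0<a<\frac12$, and let $\CK^+g=2Q^+(\bar F,g)+\nu[g]\bar F$. There are $R$ and $\theta_1<1$ such that
\[
\CK^+\Phi\le\theta_1\bar\nu\,\Phi\quad\text{and}\quad\CK^+(1/w)\le\theta_1\bar\nu/w\qquad\text{for }|v|>R .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{gain}(b) and \eqref{carl}, $\CK^+(1/w)\le(\theta\bar\nu+C)/w$. By conservation of energy and $|v'|\ge|v-(v\cdot\omega)\omega|$,
\[
Q^+(\bar F,\Phi)\le C\Phi(v)\iint\lv\lu\,\Phi(u)\,e^{-(\frac12-a)|v-(v\cdot\omega)\omega|^2}\dd\omega\dd u\le C\Phi(v).
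\]
Also $\nu[\Phi]\bar F\le C\Phi$. Since $\bar\nu\ge C^{-1}\lv$, any $\theta_1\in(\theta,1)$ works for large $R$.
\end{proof}

Finally, we quote the velocity averaging theorem.

\begin{lemma}[\cite{GLPS}]\label{aver}
Let $\Omega\subset\R_t\times\R_x$ be open. Suppose that $wg^n$ is bounded in $L^\infty$, that $g^n\rightharpoonup g$ weak-$*$, and that $\Tr g^n$ is bounded in $L^2_{\rm loc}(\Omega\times\R^3)$. Then $\int g^n\varphi\dd v\to\int g\varphi\dd v$ in $L^1_{\rm loc}(\Omega)$ whenever $\varphi/w\in L^1(\R^3)$.
\end{lemma}

The cited theorem covers $\varphi\in C_c$, and the general case follows by density. We apply it inside the limiting gas domain. The layers next to the walls are negligible because of the uniform bound.

\begin{thebibliography}{99}

\bibitem{ACMP} K. Aoki, G. Cavallaro, C. Marchioro and M. Pulvirenti, On the motion of a body in thermal equilibrium immersed in a perfect gas, \emph{M2AN Math. Model. Numer. Anal.} 42 (2008), 263--275.

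\bibitem{AN} L. Arkeryd and A. Nouri, Boltzmann asymptotics with diffuse reflection boundary conditions, \emph{Monatsh. Math.} 123 (1997), 285--298.

\bibitem{BCP} A. Biryuk, W. Craig and V. Panferov, Strong solutions of the Boltzmann equation in one spatial dimension, \emph{C. R. Math. Acad. Sci. Paris} 342 (2006), 843--848.

\bibitem{Bo} J.-M. Bony, Solutions globales born\'ees pour les mod\`eles discrets de l'\'equation de Boltzmann en dimension 1 d'espace, \emph{Journ\'ees \'Equations aux d\'eriv\'ees partielles} (1987), Exp. XVI.

\bibitem{Br} M. Briant, Perturbative theory for the Boltzmann equation in bounded domains with different boundary conditions, arXiv:1507.03153.

\bibitem{CMP} S. Caprino, C. Marchioro and M. Pulvirenti, Approach to equilibrium in a microscopic model of friction, \emph{Comm. Math. Phys.} 264 (2006), 167--189.

\bibitem{Ce} C. Cercignani, A remarkable estimate for the solutions of the Boltzmann equation, \emph{Appl. Math. Lett.} 5 (1992), no. 5, 59--62.

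\bibitem{CDL} S. Chang, R. Duan and S. Liu, On a free boundary problem of the Boltzmann equation, arXiv:2607.24053.

\bibitem{DB} G. Di Blasio, Differentiability of spatially homogeneous solutions of the Boltzmann equation in the non Maxwellian case, \emph{Comm. Math. Phys.} 38 (1974), 331--340.

\bibitem{DW} R. Duan and Y. Wang, The Boltzmann equation with large-amplitude initial data in bounded domains, \emph{Adv. Math.} 343 (2019), 36--109.

\bibitem{DZ} R. Duan and Z. Zhang, Solutions to a moving boundary problem on the Boltzmann equation, arXiv:1812.04797.

\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame and R. Sentis, Regularity of the moments of the solution of a transport equation, \emph{J. Funct. Anal.} 76 (1988), 110--125.

\bibitem{GMM} M. P. Gualdani, S. Mischler and C. Mouhot, Factorization of non-symmetric operators and exponential $H$-theorem, \emph{M\'em. Soc. Math. Fr.} 153 (2017).

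\bibitem{Guo} Y. Guo, Decay and continuity of the Boltzmann equation in bounded domains, \emph{Arch. Ration. Mech. Anal.} 197 (2010), 713--809.

\bibitem{Wy} D. Wynter, Global well-posedness and large data estimates for the 1D Boltzmann equation, arXiv:2305.07626.

\bibitem{Zhu} Y. Zhu, Unconditional pointwise bounds for the hard-sphere Boltzmann equation in space dimension one, arXiv:2612.02164.

\end{thebibliography}

\end{document}
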